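# Bloch's conjecture on $K_1$ of elliptic curves over $\mathbb Q$, and exterior products of Heegner points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bloch conjectured that $V(C)=\ker(SK_1(C)\to k^\times)$ is torsion for every smooth projective curve $C$ over a number field $k$. We prove this over $\mathbb Q$ for the Fermat quartic and for every congruent number curve $E$ with $L(E,1)\ne0$. Using the recent 2-converse theorem, we prove it for every $E/\mathbb Q$ with $L(E,1)\neq0$, full rational 2-torsion and no rational cyclic 4-isogeny. We also prove the vanishing predicted by Beilinson and Bloch for special zero-cycles on $X_0(N)\times X_0(N)$.

## 1. Introduction

Rosenschon and Saito [RS] ask when an exterior product $\zeta_1\times\zeta_2$ of cycles vanishes modulo torsion. There are two basic cases. One is the product in $\mathrm{CH}^2(C_1\times C_2)$ of two degree-zero divisors on curves. The other is the product in $\mathrm{CH}^2(C,1)$ of a degree-zero divisor and a nonzero constant.

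They show that the product of non-torsion factors is non-torsion when the curves and exactly one factor are defined over an algebraically closed subfield of $\mathbb C$. Over a number field, all such products are expected to be torsion. This paper treats that remaining case.

For a smooth projective geometrically connected curve $C/k$, put
$$SK_1(C)=\mathrm{CH}^2(C,1)=\operatorname{coker}\Big(K_2(k(C))\xrightarrow{\partial}\bigoplus_{z\in C}k(z)^\times\Big),$$
and let $V(C)$ be the kernel of the norm $SK_1(C)\to k^\times$. Up to torsion, $V(C)$ is generated by traces of exterior products of the second type.

**Conjecture** (Bloch [Bl, Remark 1.24]). *If $k$ is a number field, then $V(C)$ is torsion.*

**Previous results.** The finite quotients of $V(C)$ are described by class field theory [Bl, KS]; see [Hi] for recent work. Raskind [Ra] proved that $V(C)$ is divisible modulo torsion. These results do not control $V(C)\otimes\mathbb Q$. To my knowledge, the conjecture was not known for any curve of positive genus.

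For zero-cycles, Gazaki and Love [GL] proved that $E_1(\mathbb Q)\otimes E_2(\mathbb Q)\to \mathrm{CH}^2(E_1\times E_2)$ has finite image for many explicit pairs and families of elliptic curves. Prasanna and Srinivas had earlier treated two pairs using Heegner points, in unpublished work.

**Theorem A.** *Let $E/\mathbb Q$ be an elliptic curve with $L(E,1)\neq0$. Then $V(E)$ is torsion in each of the following cases:*

*(i) $E$ is a quadratic twist of $y^2=x^3-x$;*

*(ii) $E[2]\subset E(\mathbb Q)$, and $E$ has no Galois-stable cyclic subgroup of order $4$.*

For these curves, $K_1(E)\otimes\mathbb Q\cong(\mathbb Q^\times\otimes\mathbb Q)^2$.

The space $V(C)\otimes\mathbb Q$ is a higher Chow group of the motive $h^1(C)$, so it depends additively on the isogeny class of the Jacobian. The Jacobian of $x^4+y^4=z^4$ is isogenous over $\mathbb Q$ to two copies of $y^2=x^3-x$ and one of $y^2=x^3-4x$. Both have nonzero central value. Hence **Bloch's conjecture holds for the Fermat quartic over $\mathbb Q$.**

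**Theorem B.** *Let $x,y\in X_0(N)(k)$, with $k$ a number field, have complex multiplication by orders in the same imaginary quadratic field. Then*
$$\operatorname{Tr}_{k/\mathbb Q}\big(([x]-[\infty])\times([y]-[\infty])\big)$$
*is torsion in $\mathrm{CH}^2(X_0(N)\times X_0(N))$.*

**Corollary C.** *If $E_1,E_2/\mathbb Q$ have analytic rank at most one, then $([P_1]-[O])\times([P_2]-[O])$ is torsion in $\mathrm{CH}^2(E_1\times E_2)$ for all $P_i\in E_i(\mathbb Q)$.*

**Dependence on recent preprints.** Theorem A(i), the Fermat quartic and Theorem B use only published results. Theorem A(ii) also uses (I1) below. Corollary C uses (I2), only to choose one auxiliary quadratic field.

- **(I1)** [O1] An elliptic curve over $\mathbb Q$ with a rational point of order 2 and $2^\infty$-Selmer corank one has analytic and Mordell–Weil rank one.
- **(I2)** [O2; see also BuT] For any $E/\mathbb Q$, the quadratic twists of analytic rank zero and one each have density $1/2$.

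We do not prove Bloch's conjecture when $L(E,1)=0$, nor that the whole Albanese kernel of $E_1\times E_2$ is torsion.

**Method.** A linear functional on the relevant Chow group gives a Siegel cusp form of weight 2. This step adapts Kudla's generating series [Ku] and W. Zhang's Fourier–Jacobi argument [Zh]. We show that no cusp form has the resulting local components. This proves Theorem B, and shows that symbols at Heegner points vanish in $V(E)\otimes\mathbb Q$.

We then move every symbol to Heegner points, using twists of rank one whose parameters are products of prime values of linear forms. The combination of 2-descent with such prime values is due to Koymans and Pagano [KP]. The twisting moves in §4 follow Mazur and Rubin [MR].

**Conventions.** From now on, Chow groups and the groups $V$ are tensored with $\mathbb Q$, so extension of the ground field is injective on them. For $P\in E(k)$ and $a\in k^\times$, put
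$$\{P,a\}=([P]-[O])\times a\in V(E_k).$$
This is bilinear. For a morphism $\mu:C\to E_k$ and $g,h\in k(C)^\times$, the definition of $SK_1$ gives
$$\sum_{z\in C}\operatorname{Tr}_{k(z)/k}\{\mu(z),\partial_z(g,h)\}=0.\tag{1}$$
When $k$ is a number field, write $\langle P,a\rangle=\operatorname{Tr}_{k/\mathbb Q}\{P,a\}\in V(E)$.

## 2. From CM points to Siegel cusp forms

Let $G=\mathrm{PGL}_2$ and $\mathcal Y=G(\mathbb Q)\backslash\big((\mathbb C\setminus\mathbb R)\times G(\mathbb A_f)\big)$. For $U\subset G(\mathbb A_f)$ compact open, $\mathcal Y/U$ is the set of complex points of the affine modular curve $Y_U/\mathbb Q$. Write $X_U$ for its compactification.

Let $\mathcal F$ be the space of functions $F:\mathcal Y\times\mathcal Y\to\mathbb C$, with no continuity assumed, that are right invariant under an open subgroup of $G(\mathbb A_f)^2$ and satisfy:

> **(P)** For all $g_1,g_2\in G(\mathbb A_f)$ and sufficiently small $U$, the function $y\mapsto F(yg_1,yg_2)$, extended linearly, kills the principal divisors of $Y_{U,\mathbb C}$.

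By pullback of divisors, (P) then holds on every modular curve to which the function descends. The group $G(\mathbb A_f)^2$ acts on $\mathcal F$ by right translation.

Let $K\subset M_2(\mathbb Q)$ be imaginary quadratic, with fixed points $\tau,\bar\tau$. Put $\mathbb T=K^\times/\mathbb Q^\times$, and give $\mathbb T(\mathbb Q)\backslash\mathbb T(\mathbb A_f)$ volume one. Define
$$B_K(F)=\int_{\mathbb T(\mathbb Q)\backslash\mathbb T(\mathbb A_f)}\big(F([\tau,t],[\tau,t])+F([\bar\tau,t],[\bar\tau,t])\big)\,dt.$$
By complex multiplication, $B_K((g_1,g_2)F)$ is twice the average of $F$ over the $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$-orbit of $([\tau,g_1],[\tau,g_2])$.

### The generating series

Give $W=M_2(\mathbb Q)$ the quadratic form $\det$. The group $H=\mathrm{GSO}(W)=(\mathrm{GL}_2\times \mathrm{GL}_2)/\mathbb G_m$ acts by $x\mapsto h_1xh_2^{-1}$ and maps to $G\times G$. Put $H^1=\mathrm{SO}(W)$ and
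$$R=\{(g,h)\in \mathrm{GSp}_4\times H:\ \nu(g)=\nu(h)\},$$
where $\nu$ is the similitude factor. The group $R(\mathbb A_f)$ acts on $\mathcal S=\mathcal S(W(\mathbb A_f)^2)$ by the Weil representation $\omega$. It is normalized so that $(\mathrm{diag}(1,1,\nu,\nu),h)$ sends $\varphi$ to $|\nu|^{-2}\varphi(h^{-1}\cdot)$.

For a positive definite rational symmetric $2\times2$ matrix $T$, choose $\mathbf x=(x_1,x_2)\in W^2$ with moment matrix $T$. The equations $\tau_1=x_1\tau_2=x_2\tau_2$ have one solution $z(\mathbf x)\in\mathbb H^2$. Writing $F(z,h)=F([\tau_1,h_1],[\tau_2,h_2])$, set
$$a_T(\varphi,F)=\int_{H^1_{\mathbf x}(\mathbb Q)\backslash H^1(\mathbb A_f)}\varphi(h^{-1}\mathbf x)\big(F(z(\mathbf x),h)+F(\overline{z(\mathbf x)},h)\big)\,dh.$$
This is a finite sum. By Witt's theorem it is independent of $\mathbf x$.

The plane spanned by $\mathbf x$ is $x_1K$, where $K=\mathbb Q[x_1^{-1}x_2]$, and $H^1_{\mathbf x}\cong\mathbb T$. Integrating first over this torus gives
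$$a_T(\varphi,F)=\int_{H^1_{\mathbf x}(\mathbb A_f)\backslash H^1(\mathbb A_f)}\varphi(h^{-1}\mathbf x)\,B_K\big((x_1^{-1},1)hF\big)\,dh.$$
The orbit of $\mathbf x$ is closed, so $\varphi$ can restrict to any test function on it. Therefore:

> **(F)** On a translation-stable subspace of $\mathcal F$, all $a_T(\varphi,\cdot)$ vanish if and only if all $B_K$ vanish.

**Proposition 2.1.** *The formal series $\Phi(\varphi,F)=\sum_{T>0}a_T(\varphi,F)e^{2\pi i\operatorname{tr}(TZ)}$ is a Siegel cusp form of genus 2 and weight 2. For $(g,h)\in R(\mathbb Q)$ with $\nu(g)>0$,*
$$\Phi(\omega(g,h)\varphi,hF)\big|_2\,g=\Phi(\varphi,F),\tag{2}$$
*where the slash action is normalized to be trivial on scalars.*

*Proof.* We use two theorems.

*Gross–Kohnen–Zagier, in the form of Borcherds and McGraw* [Bo, Mc]. For a rational quadratic space of signature $(1,2)$ and a congruence group, the series of Heegner divisors weighted by a Schwartz function is a modular form of weight $3/2$ for the Weil representation. Its coefficients lie in the complexified Picard group of the open curve. Its constant term is a multiple of the Hodge class. On an open modular curve this class is zero, because $\Delta$ has no zeros.

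*Bruinier–Westerholt-Raum* [BR]. Fix a representation of $\mathrm{Sp}_4(\mathbb Z)$ with finite image. A formal series of Jacobi forms of this type, whose Fourier coefficients have the $\mathrm{GL}_2(\mathbb Z)$-symmetry of a Siegel modular form, converges to a Siegel modular form.

For $g$ in the Siegel parabolic, (2) is an identity of formal series. It follows by change of variables from $z(\mathbf xA)=z(\mathbf x)$ for $A\in\mathrm{GL}_2(\mathbb Q)$, and from the invariance of $F$ under $H(\mathbb Q)$.

Let $\varphi$ range over a finite-dimensional $\mathrm{Sp}_4(\hat{\mathbb Z})$-stable subspace of $\mathcal S$. Decompose $H^1(\mathbb A_f)$ into finitely many double cosets. Then $\Phi$ is a finite linear combination of series
$$\sum_{\mathbf x\in\Gamma\backslash W^2,\ T(\mathbf x)>0}\varphi(h^{-1}\mathbf x)\,F(z(\mathbf x),h)\,e^{2\pi i\operatorname{tr}(T(\mathbf x)Z)},$$
with $\Gamma$ a neat congruence group preserving $\mathbb H^2$.

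Consider the Fourier–Jacobi coefficient of index $n>0$. Only finitely many $\Gamma$-orbits of vectors $x_2$ with $\det x_2=n$ contribute. Fix one, and write $x_1=cx_2+w$ with $w\in x_2^\perp$. As a function of $x_1$, the Schwartz function is a finite sum of products $\varphi'(c)\varphi''(w)$. Each product contributes
$$\Big(\sum_{c\in\mathbb Q}\varphi'(c)\,q^{nc^2}\zeta^{2nc}\Big)\Big(\sum_{w\in\Gamma_{x_2}\backslash x_2^\perp,\ \det w>0}\varphi''(w)\,F(z(w,x_2),h)\,q^{\det w}\Big).$$

The first factor is a Jacobi theta series of weight $1/2$. In the second, the points $z(w,x_2)$ are the Heegner points on the modular curve $\Gamma_{x_2}\backslash\{(x_2\tau,\tau)\}$. By (P), $F$ defines a functional on the Picard group of that curve. So the second factor is modular of weight $3/2$.

The Weil representation of $\mathrm{SL}_2$ for $W$ is the tensor product of those for $\mathbb Qx_2$ and $x_2^\perp$. Hence each Fourier–Jacobi coefficient is a Jacobi form of weight 2 and of the required type.

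By [BR], $\Phi$ converges and satisfies (2) for $\mathrm{Sp}_4(\mathbb Z)$. Together with the parabolic case, this gives (2) in general. Only $T>0$ occurs for every $\varphi$, so (2) also gives cuspidality. ∎

By definition, $\Phi(\omega(1,h)\varphi,hF)=\Phi(\varphi,F)$ for $h\in H^1(\mathbb A_f)$. So, for $\nu(g_\infty)>0$ and any $h$ with $\nu(h)=\nu(g_f)$, the formula
$$\Theta(\varphi,F)(g_\infty g_f)=\big(\Phi(\omega(g_f,h)\varphi,hF)|_2\,g_\infty\big)(i1_2)$$
is independent of $h$. By (2), it defines a cusp form on $\mathrm{GSp}_4(\mathbb A)$. Scalar pairs $(z,z)$ act trivially on $\varphi$ and $F$, so the central character is trivial. The map $\Theta$ is $R(\mathbb A_f)$-equivariant.

**Proposition 2.2.** *Let $\mathcal F_0\subset\mathcal F$ be translation-stable. Suppose each of its elements is, for almost all primes $q$, a Hecke eigenfunction in the two variables with Satake parameters $\alpha_q^{\pm1}$ and $\beta_q^{\pm1}$. Suppose some $B_K$ is nonzero on $\mathcal F_0$.*

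*Then $\Theta$ induces a nonzero equivariant map $\mathcal S\otimes\mathcal F_0\to\Pi_f$, where $\Pi$ is an irreducible cuspidal representation of $\mathrm{PGSp}_4(\mathbb A)$ generated by a holomorphic form of weight 2. For almost all $q$, its Satake parameter is $\operatorname{diag}(\alpha_q,\beta_q,\beta_q^{-1},\alpha_q^{-1})$.*

*Proof.* By (F), $\Theta$ is nonzero on $\mathcal S\otimes\mathcal F_0$. Project to an irreducible summand of the cuspidal spectrum.

The last assertion is the local Eichler commutation relation [Yo, §5]. On the characteristic function of $M_2(\mathbb Z_q)^2$, the spherical Hecke algebra of $\mathrm{GSp}_4$ acts through that of $H$, by the homomorphism dual to the direct sum of Satake parameters. This is an identity of local Schwartz functions, so it applies to any eigenfunction $F$. ∎

## 3. Two vanishing theorems

### Proof of Theorem B

Let $\ell$ be a linear functional on $\mathrm{CH}^2(X_0(N)^2_{\mathbb C})$, and put
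$$F(y_1,y_2)=\ell\big(([y_1]-[\infty])\times([y_2]-[\infty])\big).$$
The cycle attached to $(yg_1,yg_2)$ is the image of $y\in X_U$ under a correspondence. It vanishes when $y$ is a cusp, by Manin–Drinfeld. Thus (P) holds.

The Hecke operators prime to $N$ act semisimply on $J_0(N)$ up to isogeny. So $F$ is a finite sum of elements of $\mathcal F$ having the eigenvalues of pairs $\pi_1,\pi_2$ of cuspidal representations of $G(\mathbb A)$. It suffices to show that every $B_K$ kills all translates of each summand.

Suppose not. Apply Proposition 2.2 and restrict the cusp forms to $\mathrm{Sp}_4(\mathbb A)$. We obtain an irreducible cuspidal representation $\Pi'$ of $\mathrm{Sp}_4(\mathbb A)$ with these properties:

- For each prime $p$, $\Pi'_p$ occurs in the theta correspondence with the split quaternary space.
- $\Pi'_\infty$ is the lowest weight module of scalar weight 2. It occurs with a definite quaternary space, as the lift of the trivial representation of $\mathrm O(4)$.
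- Its partial standard $L$-function is $\zeta^S(s)L^S(s,\pi_1\times\pi_2)$.

This $L$-function has a pole at $s=1$, because the second factor does not vanish there [Sh]. By Kudla–Rallis [KR, Theorem 7.2.5], such a pole implies that $\Pi'$ has a nonzero theta lift to a rational quaternary space of square discriminant. That space is similar to the norm form of a quaternion algebra $D$.

By the conservation relations [SZ], no irreducible representation of $\mathrm{Sp}_4(\mathbb Q_v)$ occurs with both the split and an anisotropic quaternary space. Indeed, the first occurrence dimensions in the two Witt towers have sum at least 12. So $D$ is split at every prime and ramified at infinity, which is impossible. ∎

### Proof of Corollary C

By Kolyvagin [Ko], we may assume both analytic ranks are one. Let $N$ be the product of the conductors. The imaginary quadratic fields $K$ in which all primes dividing $N$ split have positive density, and for them both twists $E_i^K$ have root number $+1$. By (I2), we can choose $K$ with $L(E_1^K,1)L(E_2^K,1)\ne0$.

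Let $y_K\in J_0(N)(K)$ be the Heegner divisor. Summing Theorem B over pairs of Heegner points gives
$$y_K\times y_K+\bar y_K\times\bar y_K=0.$$
By Gross–Zagier and Kolyvagin [GZ, Ko], the image of $y_K$ spans $E_i(K)\otimes\mathbb Q=E_i(\mathbb Q)\otimes\mathbb Q$. Push the identity forward to $E_1\times E_2$. ∎

### Symbols at Heegner points

Let $\pi_E$ be the $\mathbb Q$-vector space spanned by the $\mathbb Q$-morphisms $\mu:X_U\to E$ that send cusps to torsion points, for varying $U$. Then $\pi_E\otimes\mathbb C$ is the finite part of the cuspidal representation $\pi$ attached to $E$ [YZZ]. Define the Heegner point
$$P_K(\mu)=\int_{\mathbb T(\mathbb Q)\backslash\mathbb T(\mathbb A_f)}\mu([\tau,t])\,dt\ \in E(K)\otimes\mathbb Q.$$

**Theorem 3.1.** *If $E(\mathbb Q)$ is finite, then $\langle P_K(\mu),a\rangle=0$ for every imaginary quadratic $K$, every $\mu\in\pi_E$ and every $a\in K^\times$.*

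*Proof.* Fix a prime $p=\mathfrak p\bar{\mathfrak p}$ split in $K$, and put $u_p=p^{12}\Delta(p\tau)/\Delta(\tau)$. Inside $\varinjlim\mathcal O(Y_{U,\mathbb C})^\times\otimes\mathbb Q$, let $\mathcal U$ be spanned by the translates of $u_p$ and by the space $\mathcal U_0=\mathbb C^\times\otimes\mathbb Q$ of constants. For a functional $\ell$ on $V(E_{\mathbb C})$, put
$$F_{\mu,u}(y_1,y_2)=\ell\{\mu(y_1),u(y_2)\}\qquad(\mu\in\pi_E,\ u\in\mathcal U).$$
Let $\mathcal F_0$ be the span of these functions.

To check (P), apply (1) on $X_U$ to a rational function and a translate of $u$. The terms at the cusps vanish, since the cusps map to torsion points. The remaining terms give (P).

We claim that all the functionals $B_{K'}$ vanish on $\mathcal F_0$. Suppose not. Each $u\in\mathcal U$ has $T_q$-eigenvalue $q+1$ for almost all $q$, because
$$\Delta(q\tau)\prod_{b\bmod q}\Delta\Big(\frac{\tau+b}q\Big)=\pm\Delta(\tau)^{q+1}.$$
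Proposition 2.2 therefore gives a cuspidal $\Pi$ with partial spinor $L$-function
$$L^S(s,\pi)\,\zeta^S(s+\tfrac12)\,\zeta^S(s-\tfrac12).$$
This has a pole at $s=3/2$. By Piatetski-Shapiro [PS, Theorem 2.2], a cuspidal representation with such a pole is, up to twist, a theta lift from $\widetilde{\mathrm{SL}}_2$ to $\mathrm{SO}_5=\mathrm{PGSp}_4$. The local components of these Saito–Kurokawa lifts are not generic [PS, Sc]. So $\Pi_p$ is not generic.

We now compute $\Pi_p$ in a second way. For a constant $c$ and any $K'$,
$$B_{K'}(F_{\mu,c})=\ell\{P_{K'}(\mu)+\overline{P_{K'}(\mu)},\,c\}=0,$$
since $E(\mathbb Q)$ is finite. By (F), the map to $\Pi_f$ factors through $\mathcal S\otimes\pi_E\otimes(\mathcal U/\mathcal U_0)$.

The unit $u_p$ is fixed by the stabilizer of an oriented edge of the Bruhat–Tits tree of $G(\mathbb Q_p)$. Reversing the edge inverts $u_p$ modulo constants. The product over the edges leaving a vertex is a unit on the $j$-line, hence constant. These are the defining relations of the Steinberg representation $\mathrm{St}$, realized as $H^1_c$ of the tree. Thus $\mathcal U/\mathcal U_0$ is a sum of copies of $\mathrm{St}$ under $G(\mathbb Q_p)$.

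It follows that $\Pi_p$ is a local theta lift of the tempered representation $\pi_p\boxtimes\mathrm{St}$ of $\mathrm{GSO}(2,2)$. A tempered representation of $\mathrm{GSO}(2,2)$ has a unique irreducible theta lift to $\mathrm{GSp}_4$, and that lift is generic [GT, §8]. This contradiction proves the claim.

Choose a translate $u$ of $u_p$ whose values at the points $[\tau,t]$ are $\Delta(\mathfrak p^{-1}\mathfrak a)/\Delta(\mathfrak a)$, with $\mathfrak a$ running through the ideal classes of $K$. Write $\mathfrak p^{h}=(\alpha_{\mathfrak p})$, where $h$ is the class number. The product of these values telescopes to $\alpha_{\mathfrak p}^{12}$.

Averaging the identity $B_K(F_{t\mu,u})=0$ over $t\in\mathbb T(\mathbb Q)\backslash\mathbb T(\mathbb A_f)$ gives
$$\ell\big(\{P_K(\mu),\alpha_{\mathfrak p}\}+\{\overline{P_K(\mu)},\bar\alpha_{\mathfrak p}\}\big)=0.$$
Since $\ell$ is arbitrary, $\langle P_K(\mu),\alpha_{\mathfrak p}\rangle=0$. For $a\in\mathbb Q^\times$ we have $\langle P,a\rangle=\{P+\bar P,a\}=0$. Finally, $\mathbb Q^\times$ and the $\alpha_{\mathfrak p}$ span $K^\times\otimes\mathbb Q$. ∎

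## 4. A supply of Heegner points

From now on $E$ is as in Theorem A. Thus $E(\mathbb Q)$ is finite [Ko]. Write
$$E:\ my^2=f(x)=(x-e_1)(x-e_2)(x-e_3),\qquad e_i\in\mathbb Z,\quad e_1=0.$$
In case (i), $(e_2,e_3)=(-1,1)$ and $m>0$ is squarefree. In case (ii), $m=1$.

For $\xi=(a,b)$, put $\lambda_0(\xi)=a$ and $\lambda_i(\xi)=b-e_ia$. Then $f(b/a)=\lambda_0\lambda_1\lambda_2\lambda_3$ modulo squares. Call $\xi\in\mathbb Q^2$ **good** if $K=\mathbb Q(\sqrt{mf(b/a)})$ is imaginary quadratic and $E(K)\otimes\mathbb Q$ is spanned by a Heegner point $P_K(\mu)$.

Let $S_1$ consist of $\infty$ and the primes dividing $2m\prod_{i<j}(e_i-e_j)$. A **pattern** is a finite set of places $S_0\supset S_1$, together with vectors $\xi_v\in\mathbb Q_v^2$ for $v\in S_0$ on which no $\lambda_i$ vanishes. A vector $\xi\in\mathbb Q^2$ **fits** the pattern if:

- $\lambda_i(\xi)\in\lambda_i(\xi_v)\mathbb Q_v^{\times2}$ for all $i$ and all $v\in S_0$;
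- each $\lambda_i(\xi)$ has odd valuation at exactly one prime $p_i\notin S_0$, and these four primes are distinct.

The **sign** of a fitting vector is the Hilbert symbol $\varepsilon(\xi)=(a,b)_{p_0}$.

The pattern determines the square class of each $p_i$ at each $v\in S_0$. Modulo $p_i$, the ratios of the three forms other than $\lambda_i$ are fixed $S_1$-units. By quadratic reciprocity, the pattern and the sign therefore determine all the Legendre symbols $(p_j/p_i)$.

**Proposition 4.1.** *There are a pattern and a sign $\varepsilon_0$ such that every fitting vector of sign $\varepsilon_0$ is good.*

### Proof in case (i)

Here both signs work. Take $S_0=S_1$, with $\xi_\infty=(2,1)$, $\xi_2=(48,3)$, and $\xi_p=(p^2,1)$ for odd $p\mid m$. For a fitting vector, the numbers $a,b,a+b,a-b$ are squares times primes
$$(p_0,p_1,p_2,p_3)\equiv(3,3,3,5)\pmod 8.$$
Put $n=p_0p_1p_2p_3\equiv7\pmod 8$. Then $K=\mathbb Q(\sqrt{-mn})$, and $E^K$ is the curve $ny^2=x^3-x$.

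Let $g(d)=\#\,2\mathrm{Cl}(\mathbb Q(\sqrt{-d}))$. Tian, Yuan and Zhang [TYZ, Theorem 1.2] prove that, for squarefree $n\equiv7\pmod8$, this curve has analytic rank one whenever
$$\sum_{\substack{n=d_0d_1\cdots d_r\\ d_i\equiv1\ (8)\text{ for }i>0}}\ \prod_ig(d_i)\tag{3}$$
is odd. The sum is over unordered factorizations with all $d_i>1$.

Let $[\,\cdot/\cdot\,]$ denote the Legendre symbol with values in $\mathbb F_2$. Put $s=[p_1/p_0]$ and $s'=s+1$. The Rédei matrix of $n$ has off-diagonal entries $[p_j/p_i]$ and row sums zero. The linear relations among $a,b,a\pm b$ and quadratic reciprocity show that it equals
$$\begin{pmatrix}s'&s&s&s'\\ s'&s'&s'&s'\\ s'&s&s'&s\\ s'&s'&s&s\end{pmatrix}.$$
Its rank is 3 if $s=0$ and 2 if $s=1$. By Rédei's criterion, $g(n)\equiv s'\pmod2$.

The other terms of (3) are $g(p_kp_3)g(p_ip_j)$ with $\{i,j,k\}=\{0,1,2\}$. Rédei's criterion gives $g(p_kp_3)\equiv[p_k/p_3]$. It also shows that $g(p_ip_j)$ is odd: ordering the two primes so that $[p_j/p_i]=1$, the relevant rows on the columns $p_i,p_j,2$ are $(1,1,1)$ and $(0,0,1)$, which are independent. So (3) is congruent to
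$$s'+(s'+s'+s)=1.$$

Hence $L(E/K,\cdot)$ has a simple zero at the centre, and $E(K)$ has rank one. By Yuan–Zhang–Zhang [YZZ, Theorems 1.2 and 1.3], there is a non-torsion Heegner point from the Shimura curve whose ramification set $\Sigma$ is prescribed by the local root numbers.

The set $\Sigma$ has odd cardinality, contains $\infty$, and contains no prime at which $\pi$ is a principal series. Our $\pi$ is a principal series at every odd prime. So $\Sigma=\{\infty\}$, the Shimura curve is a modular curve, and $\xi$ is good. ∎

### Proof in case (ii)

Let $\mathcal D$ be the set of negative squarefree integers that are squares in $\mathbb Q_p$ for all primes $p\in S_1$. For $d\in\mathcal D$, the field $\mathbb Q(\sqrt d)$ satisfies the Heegner hypothesis, and the twist $E^d$ has root number $-1$. By the 2-parity theorem [Mo], $\mathrm{Sel}_d=\mathrm{Sel}_2(E^d)$ has odd dimension.

If this dimension is 3, then (I1) and [GZ, Ko] show that a Heegner point spans $E(\mathbb Q(\sqrt d))\otimes\mathbb Q$. We construct a pattern that forces dimension 3.

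Put $M=E[2]$, and let $\mathcal G$ be the Galois group of the compositum of all quadratic fields. Then $\mathrm{Sel}_d\subset\mathrm{Hom}(\mathcal G,M)$. Write $\mathrm{ev}_\sigma$ for evaluation at $\sigma$. For an odd prime $q$, let $v_q(c)$ be the value of $c$ on the generator of inertia at $q$.

An element $\sigma$ acts on $E^d[4]$ as $1+2A_\sigma$, with $A_\sigma\in\mathrm{End}(M)$. The Kummer map $\kappa_d:M\to\mathrm{Sel}_d$ is given by $\kappa_d(z)(\sigma)=A_\sigma z$. It satisfies $\kappa_{dr}(z)=\kappa_d(z)+\chi_rz$, where $\chi_r$ is the additive character of $\mathbb Q(\sqrt r)$. At $q\mid d$, the local condition is $\kappa_d(M)$, and $v_q(\kappa_d(z))=z$.

**Step 1: the matrices $A_\sigma$.** They form a subspace $\mathcal A$ containing $1$. By hypothesis, $\mathcal A$ preserves no line in $M$.

The space $\mathcal A$ is spanned by invertible elements. Indeed, if neither $A$ nor $A+1$ is invertible, then $A=\operatorname{diag}(1,0)$ in some basis. Irreducibility provides an element with both off-diagonal entries equal to 1. So $\mathcal A$ contains $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, whose sum is $A$.

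The group generated by the invertible elements therefore preserves no line. So it contains an element $\zeta$ of order 3.

**Step 2: a twisting move.** *Suppose evaluation at $\sigma_1,\dots,\sigma_k$ maps $\mathrm{Sel}_d$ onto $M^k$, with kernel $Z$. Then there is $d'=dr\in\mathcal D$, with $r$ a product of $k+1$ new primes, such that $\mathrm{Sel}_{d'}=\kappa_{d'}(M)\oplus Z$.*

Work in the maximal multiquadratic extension unramified outside $S_1$ and $d$. Choose primes $q_1,\dots,q_{k+1}$ with Frobenius elements $\sigma_1,\dots,\sigma_k,\prod\sigma_i$. Their product $r$ is a square at all places in $S_1$ or dividing $d$. So the local conditions change only at the $q_i$.

For $c\in\mathrm{Sel}_d$ and $c'\in\mathrm{Sel}_{d'}$, global reciprocity gives
$$\sum_i\mathbf e\big(c(\mathrm{Frob}_{q_i}),v_{q_i}(c')\big)=0,$$
where $\mathbf e$ is the Weil pairing. By surjectivity, the $v_{q_i}(c')$ all equal some $z$. Then $c'-\kappa_{d'}(z)$ is unramified, hence trivial, at every $q_i$. So it lies in $Z$. The reverse inclusion is clear.

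**Step 3: reaching dimension 3.** Put
$$\mathcal L_d=\{\mathrm{ev}_\tau:A_\tau=0\}\subset\mathrm{Hom}(\mathrm{Sel}_d/\kappa_d(M),M).$$
Choose $d$ with $\dim\mathrm{Sel}_d$ minimal and, subject to this, $\dim\mathcal L_d$ maximal. Fix $\tau_0$ with $A_{\tau_0}=1$, and identify $\mathrm{Sel}_d/\kappa_d(M)$ with $Z_0=\ker\mathrm{ev}_{\tau_0}$.

If $A_\sigma$ is invertible, apply Step 2 to $\sigma$. This preserves the Selmer dimension, and $c\mapsto c-\kappa_d(A_\sigma^{-1}c(\sigma))$ identifies $Z_0$ with $Z$. The character $\chi_r$ is independent of all the old characters. So $\mathcal L_{d'}$ contains both $\mathcal L_d$ and $\mathrm{ev}_{\tau_0}|_Z$. The latter corresponds to $A_\sigma^{-1}\mathrm{ev}_\sigma|_{Z_0}$. By maximality,
$$A_\sigma^{-1}\mathrm{ev}_\sigma|_{Z_0}\in\mathcal L_d.$$

Replacing $\sigma$ by $\sigma\tau$ with $A_\tau=0$ shows that $\mathcal L_d$ is stable under $A_\sigma^{-1}$. Hence it is stable under $A_\sigma$ and $\zeta$. By Step 1, it contains $\mathrm{ev}_\sigma|_{Z_0}$ for every $\sigma$, so it separates the points of $Z_0$.

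If $\dim Z_0\ge2$, then $\mathcal L_d$ contains a surjection $\mathrm{ev}_\tau$. For otherwise it contains two rank-one maps with different kernels. After applying $\zeta$ to one if necessary, their images differ, and their sum is surjective. Step 2 applied to $(\tau_0,\tau)$ would then lower the Selmer dimension by 2.

So $\dim Z_0\le1$, and parity gives $\dim\mathrm{Sel}_d=3$. Also $\mathcal L_d=\mathrm{Hom}(Z_0,M)$, since it is nonzero and $\zeta$-stable.

**Step 4: the pattern.** Take $c\in\mathrm{Sel}_d\setminus\kappa_d(M)$. For any $z\in M$, Step 3 gives $\sigma$ with $A_\sigma=1$ and $c(\sigma)=z$. After the corresponding move, $c+\chi_rz$ lies in $\mathrm{Sel}_{d'}\setminus\kappa_{d'}(M)$. It has the same values $v_q$ at the old primes, and the value $z$ at the new ones. The conclusions of Step 3 persist. So we may assume that $v_q(c)$ takes all four values as $q$ runs over the primes dividing $d$.

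By (I1), $c$ is the class of a non-torsion point on $dy^2=f(x)$. Write its abscissa as $b/a$ in lowest terms. The class $c$ is represented by $(d\lambda_0\lambda_j)_{j=1,2,3}$. Each $q\mid d$ divides exactly one $\lambda_i(a,b)$, to an odd power, and the four indices $i$ correspond bijectively to the four values of $v_q(c)$.

We can therefore choose a prime $p_i\mid d$ dividing $\lambda_i(a,b)$ for each $i$. Let $S_0$ consist of $S_1$ and the remaining primes dividing $d$. Take $\xi_v=(a,b)$ for $v\in S_0$, and $\varepsilon_0=\varepsilon(a,b)$.

Another fitting vector of this sign gives primes $p_i'$ and a twist $d'=d\prod p_i'/p_i\in\mathcal D$. The substitution $p_i\mapsto p_i'$ preserves all square classes at $S_0$ and all Legendre symbols among the four primes. These data determine the linear equations defining the Selmer group. Hence $\dim\mathrm{Sel}_{d'}=3$, and the vector is good. ∎

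## 5. Proof of Theorem A

### Reduction to quadratic points

The first lemma is an argument in the style of Bass and Tate [BT].

**Lemma 5.1.** *The space $V(E)$ is spanned by the symbols $\langle P,a\rangle$ with $[\mathbb Q(P):\mathbb Q]\le2$ and $a\in\mathbb Q(P)^\times$.*

*Proof.* Symbols at points of arbitrary degree span $V(E)$. Let $P$ have degree $n\ge3$, and put $r=\lfloor n/2\rfloor+1<n$. Evaluation embeds the $r$-dimensional space $H^0(E,\mathcal O(rO))$ into $\mathbb Q(P)$. Since $2r>n$, we can write $a=h_1(P)/h_2(P)$ with $h_1,h_2$ in this space.

Choose $g$ whose divisor is the closed point $P$ minus a divisor supported on $E(\mathbb Q)$. Applying (1) to $g$ and $h_1/h_2$ expresses $\langle P,a\rangle$ through points of degree at most $r$. Conclude by induction. ∎

Since $E(\mathbb Q)$ is finite, $\langle P,a\rangle=0$ if $P$ or $a$ is rational.

Call a non-torsion quadratic point **of the first kind** if its trace is $O$, and **of the second kind** if its trace is $(0,0)$. Every non-torsion quadratic point has a multiple of the first kind.

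Put $w=y/x$, which has polar divisor $[O]+[(0,0)]$. For $P$ of the first kind, $x(P)$ is rational and $w(P)$ is not. For $Q$ of the second kind, $w(Q)$ is rational and $x(Q)$ is not. Applying (1) to $x-x(P)$ and $w-w(Q)$ gives
$$c(P,Q):=\langle P,\,w(P)-w(Q)\rangle=\langle Q,\,x(Q)-x(P)\rangle.\tag{4}$$

Every irrational element of $\mathbb Q(P)$ is a rational multiple of $w(P)-s$ for some $s\in\mathbb Q$. If the fibre $w=s$ consists of torsion points, then $\langle P,w(P)-s\rangle=0$ by (1). Otherwise $s=w(Q)$ for some $Q$ of the second kind. Therefore:

> **(G)** For fixed $P$ of the first kind, every nonzero value of $\langle P,\cdot\rangle$ is some $c(P,Q)$. The elements $c(P,Q)$ span $V(E)$.

### Moving symbols to Heegner points

We use the theorem of Green, Tao and Ziegler [GTZ] in the following form; compare [HSW, Proposition 1.2].

**Lemma 5.2.** *Let $\Lambda_1,\dots,\Lambda_r$ be pairwise non-proportional linear forms on $\mathbb Q^2$. Let $\Sigma$ be a finite set of places containing $\infty$ and the primes $\le r$, outside which the forms are integral and primitive. For $v\in\Sigma$, let $\xi_v\in\mathbb Q_v^2$ be a vector on which no $\Lambda_j$ vanishes.*

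*Then there is $\xi\in\mathbb Q^2$ such that $\Lambda_j(\xi)\in\Lambda_j(\xi_v)\mathbb Q_v^{\times2}$ for all $j$ and $v\in\Sigma$, and the $\Lambda_j(\xi)$ are $\Sigma$-units times distinct primes outside $\Sigma$.*

*Proof.* Scale the $\xi_p$ by squares to make them integral. Restrict $\xi$ to a sufficiently fine congruence class around them, and to a narrow real cone around $\xi_\infty$. Divide each form by its fixed $\Sigma$-part and sign. The resulting affine-linear system has finite complexity and no local obstruction. The asymptotic formula of [GTZ] gives simultaneous prime values. Solutions with two equal values lie on finitely many lines and are negligible. ∎

**Proposition 5.3.** *Let $Q$ be of the second kind, and put $L=\mathbb Q(Q)$. There is a finite set of primes $S$ such that $\langle Q,\beta\rangle=0$ for every $\beta\in L^\times$ that is a unit at all primes above $S$.*

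*Proof.* Identify $\mathbb Q^2$ with $L$ by $(a,b)\mapsto a\,x(Q)-b$. If $\xi=(a,b)$ is good, then Theorem 3.1 kills all symbols at the point with abscissa $b/a$. The reciprocity used in (4) then gives
$$\langle Q,\xi\rangle=0\qquad\text{for good }\xi.\tag{5}$$
We will write powers of $\beta$ as ratios of good vectors.

**Choice of $S$.** Fix the pattern of Proposition 4.1. Write $\lambda_i(\xi)=\operatorname{Tr}_{L/\mathbb Q}(\theta_i\xi)$. Let $S$ contain the primes in $S_0$, the primes $\le40$, the primes ramified in $L$, and those above which some $\theta_i$ is not a unit. For $p\in S\setminus S_0$, put $\xi_p=(p^2,1)$. All $\lambda_i(\xi_p)$ then have even valuation.

Let $\mathcal N\subset\prod_{p\in S}(\mathcal O_L\otimes\mathbb Z_p)^\times$ be an open subgroup so small that multiplying the $\xi_p$ by its elements preserves the square classes of the $\lambda_i(\xi_p)$. Put $\Gamma=L^{\times2}\cap\mathcal N$. Every element that is a unit above $S$ has a power in $\Gamma$.

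By weak approximation, $\Gamma$ is dense in the identity component of $(L\otimes\mathbb R)^\times$. So it is generated by its elements in any neighbourhood of 1. It therefore suffices to treat an irrational $\beta\in\Gamma$ close to 1 in $L\otimes\mathbb R$.

**Ten fitting vectors.** Choose a split prime $q\notin S$, prime to $\beta$, with a factor $\mathfrak q$ generated by a totally positive element of $\mathcal N$. Multiply this generator by an element of $\Gamma$ prime to $q$, to obtain $\delta\in\mathcal N$ close to 1 in $L\otimes\mathbb R$. Then $\delta$ has valuations $1$ and $0$ at $\mathfrak q$ and $\bar{\mathfrak q}$, and even valuation elsewhere.

Let $\gamma$ run over the ten elements $\beta^k,\ \beta^k\delta$ with $0\le k\le4$. The ratios of distinct $\gamma$ are irrational and close to 1. So the forty forms $\xi\mapsto\lambda_i(\gamma\xi)$ are pairwise non-proportional.

For $p\notin S$, each $\gamma$ is an even power of $p$ times an element of $\mathcal O_L\otimes\mathbb Z_p$ not divisible by $p$. Each of the forty forms is thus an even power of $p$ times a primitive form on this lattice. As $p>40$, there is $\xi_p$ at which all forty have even valuation.

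Apply Lemma 5.2 to these local vectors, with $\Sigma$ sufficiently large and containing $q$. We get $\xi$ for which all ten vectors $\gamma\xi$ fit the pattern.

**Their signs.** Let $\eta=\beta^k\xi=(a,b)$ and $\delta\eta=(a',b')$. Put $D=N_{L/\mathbb Q}(\delta)$. Multiplication by $\delta$ and its inverse give relations
$$a'=ra+cb,\qquad Da=r'a'-cb',$$
with rational coefficients depending only on $\delta$, and $c\ne0$. We may assume that $c,D$ are $\Sigma$-units and $r,r'$ are $\Sigma$-integers.

Let $p_0,p_0'$ be the primes outside $\Sigma$ dividing $a,a'$. Then
$$\varepsilon(\eta)=(a,ca')_{p_0},\qquad\varepsilon(\delta\eta)=(a',-cDa)_{p_0'}.$$
Hilbert reciprocity gives
$$\varepsilon(\eta)\,\varepsilon(\delta\eta)=\prod_{v\in\Sigma}(a,a')_v\,(a,c)_v\,(a',-cD)_v.\tag{6}$$

The right side depends only on $k$ and the local vectors $\xi_v$. Replace $\xi_q$ by $\rho\xi_q$, with $\rho\in\mathbb Z_q^\times$ a non-square. Since $a,a'$ have even valuation at $q$ and $v_q(D)=1$, this multiplies (6) by $(\rho,-D)_q=-1$ for every $k$.

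So for one of the two choices of $\xi_q$, (6) equals $-1$ for at least three of the five values of $k$. For each such $k$, one of $\beta^k\xi$ and $\beta^k\delta\xi$ has sign $\varepsilon_0$ and is good. Two of these good vectors involve the same power of $\delta$, so their ratio is a nonzero power of $\beta$. By (5), $\langle Q,\beta\rangle=0$. ∎

### Removing the exceptional primes

Let $Q_0,Q$ be of the second kind. Then $P=2Q_0$ is of the first kind. Choose $S$ so that Proposition 5.3 holds for both $Q_0$ and $Q$. The homomorphisms $\langle P,\cdot\rangle$ and $\langle Q,\cdot\rangle$ then depend only on valuations above $S$.

Put $n_k=1+k!$. The points of $E$ over a $p$-adic field form a profinite group, so $n_kP\to P$ at every place above $S$. For large $k$, the two expressions in (4) give
$$c(n_kP,Q)=n_k\langle P,\,w(n_kP)-w(Q)\rangle=n_k\,c(P,Q)$$
and
$$c(n_kP,Q)=\langle Q,\,x(Q)-x(n_kP)\rangle=c(P,Q).$$
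Hence $c(P,Q)=0$ for every $Q$.

By (G), $\langle P,\cdot\rangle=0$, and so $\langle Q_0,\cdot\rangle=0$. Since $Q_0$ was arbitrary, all the elements (4) vanish. They span $V(E)$, which proves Theorem A. ∎
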